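# Sharp rates and a uniform central limit theorem for empirical optimal transport potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Brenier potential from a regular source when its regular target is replaced by an arbitrary measure. The $L^p$ error of the map is comparable to the $p$-Wasserstein distance between the targets, for every $2\le p<\infty$. For perturbations carried by the original support, the $L^q$ error of the potential is comparable to a $W^{-2,q}$ norm, with no remainder, for $1<q<d/(d-2)$. We deduce the exact $L^q$ rates of the empirical potential for all finite $q$, with the exact constant in dimension four. In dimensions two and three we prove a central limit theorem and bootstrap consistency in Hölder norms, up to the optimal exponent. This gives pointwise inference and uniform confidence bands.

## 1. Setting and results

Let $d\ge2$. We work under the hypotheses of González-Sanz, Mordant and Sheng [GMS]:

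- $\Omega\subset\mathbb R^d$ is bounded, open and connected, with $C^{2,\alpha}$ boundary.
- $\mu$ is a probability measure on $\Omega$ with density $m\in C^{1,\alpha}(\overline\Omega)$ bounded away from zero.
- $\varphi:\mathbb R^d\to\mathbb R$ is $\kappa$-strongly convex, and $C^{3,\alpha}$ near $\overline\Omega$.

Put $T=\nabla\varphi$, $\Omega'=T(\Omega)$, $S=T^{-1}$ and $\nu=T_\#\mu$. Constants depend on these data and on the exponents involved.

For a probability measure $\tilde\nu$ with finite second moment, let $\tilde\varphi$ be a convex function on $\mathbb R^d$, finite on $\Omega$, with $(\nabla\tilde\varphi)_\#\mu=\tilde\nu$. All potentials are normalized to have zero Lebesgue mean on $\Omega$. Write
$$u=\tilde\varphi-\varphi,\qquad W_p=W_p(\tilde\nu,\nu),\qquad \|\cdot\|_q=\|\cdot\|_{L^q(\Omega)}.$$
Then $\|u\|_q\asymp\inf_a\|u-a\|_{L^q(\mu)}$. When $\tilde\nu$ is the empirical measure $\hat\nu_n$ of $n$ independent samples from $\nu$, we write $\hat\varphi_n$ and $u_n$. Stars denote the nonparametric bootstrap versions.

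Let $A=m\,(D^2\varphi)^{-1}$. Let $g=\mathcal Gh=\int_\Omega G(\cdot,z)h(z)\,dz$ be the mean-zero solution of
$$-\operatorname{div}(A\nabla g)=h-\frac1{|\Omega|}\int_\Omega h\quad\text{in }\Omega,\qquad \langle A\nabla g,\mathbf n\rangle=0\quad\text{on }\partial\Omega .$$

### Previous results

For targets in a fixed ball, [GMS, Theorem 2.1] gives
$$\|u\|_q\lesssim\|\tilde\nu-\nu\|_{(C^{1,\gamma})^*}+W_2^{1+\gamma},\qquad 1<q<\tfrac d{d-1},\quad \gamma=1-\tfrac d{q'},\tag{1}$$
and a log-Lipschitz version for $q=1$. Their Theorem 2.4 bounds $\mathbb E\|u_n\|_1$ by
$$n^{-1/2}\ \ (d\le3),\qquad n^{-1/2}(\log n)^{5/2}\ \ (d=4),\qquad n^{-2/d}(\log n)^{(d+2)/d}\ \ (d\ge5).$$
Their lower bounds contain no logarithms. They also prove a central limit theorem and bootstrap consistency in $L^q$, for $q<2$ if $d=2$ and $q<6/5$ if $d=3$. These do not give pointwise inference.

To our knowledge these remain the best results on $u_n$ in this setting. The closest other results are the following.

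- Kono [K] proves limit theorems for scalar functionals of $\hat\varphi_n$, and shows that there is no nonzero limit in $H^1$.
- Letrouit and Manole [LM] bound the $L^2$ distance between potentials by $W_2$, for uniformly log-concave or compactly supported log-concave sources and arbitrary targets. They discuss the stronger $H^{-2}$ bound as a heuristic, known to be rigorous when both targets have regular densities [MBNW2].
- The map estimate $\|\nabla u\|_2\lesssim W_2$ is due to Manole, Balakrishnan, Niles-Weed and Wasserman [MBNW1].
- For uniform bipartite matching on the torus, $d\ge3$, Goldman, Koch and Trevisan [GKT] bound all moments of the displacement at the scale $n^{-1/d}(\log n)^{1+1/d}$. They build on the regularity theory of [GHO] and also treat non-quadratic costs.

### New results

**Theorem 1 (stability).**

(a) For $2\le p<\infty$ and every $\tilde\nu$ with finite $p$-th moment,
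$$W_p\le\|\nabla\tilde\varphi-\nabla\varphi\|_{L^p(\mu)}\le C\,W_p.$$

(b) Let $1<q<d/(d-2)$, meaning $1<q<\infty$ if $d=2$. For every $\tilde\nu$ carried by $\overline{\Omega'}$, the function $U=\int G(\cdot,S(y))\,d(\tilde\nu-\nu)(y)$ satisfies
$$C^{-1}\|U\|_q\le\|\tilde\varphi-\varphi\|_q\le C\|U\|_q,\qquad \|\tilde\varphi-\varphi-U\|_q\le C\,W_{2q}^2 .$$

By elliptic regularity, $\|U\|_q$ is equivalent to the norm of $S_\#(\tilde\nu-\nu)$ in the dual of $\{g\in W^{2,q'}(\Omega):\langle A\nabla g,\mathbf n\rangle=0\}$. Thus, for such targets, (b) removes the remainder from (1), weakens the norm, and makes the estimate two-sided. The restriction $q<d/(d-2)$ is necessary for the two-sided estimate, because otherwise $U\notin L^q$ when $\tilde\nu$ has an atom in $\Omega'$.

**Theorem 2 (exact rates).** For every $1\le q<\infty$,
$$\mathbb E\|\hat\varphi_n-\varphi\|_q\asymp b_n:=\begin{cases}n^{-1/2},&d\le3,\\ \sqrt{\log n/n},&d=4,\\ n^{-2/d},&d\ge5.\end{cases}$$
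For $d=4$, put $\sigma^2(x)=\dfrac{\sqrt{\det D^2\varphi(x)}}{32\pi^2\,m(x)}$ and let $N$ be standard normal. Then, in $L^1(\mathbb P)$,
$$\sqrt{\frac n{\log n}}\ \inf_a\|\hat\varphi_n-\varphi-a\|_{L^q(\mu)}\longrightarrow(\mathbb E|N|^q)^{1/q}\,\|\sigma\|_{L^q(\mu)} .$$
Moreover, the image of $\mu$ under $\sqrt{n/\log n}\;u_n/\sigma$ converges weakly, in probability, to the law of $N$.

**Theorem 3 (uniform central limit theorem).** Let $d\in\{2,3\}$ and $0<s<2-d/2$. Then $\sqrt n(\hat\varphi_n-\varphi)$ converges in law in $C^{0,s}(\overline\Omega)$ to the centered Gaussian field $Z$ with
$$\mathbb E\,Z(x)Z(x')=\operatorname{Cov}_{\mu}\big(G(x,\cdot),G(x',\cdot)\big).$$
The conditional law of $\sqrt n(\hat\varphi_n^*-\hat\varphi_n)$ converges in probability to the same limit. The threshold $2-d/2$ cannot be raised. If $\hat c_n$ is the conditional $(1-\beta)$-quantile of $\|\hat\varphi^*_n-\hat\varphi_n\|_\infty$, $0<\beta<1$, then
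$$\mathbb P\big(|\hat\varphi_n-\varphi|\le\hat c_n\text{ on }\Omega\big)\to1-\beta.$$

**Theorem 4 (uniform rates).** Let $\ell_n=(\log n/n)^{1/d}$. With probability tending to one,
$$c\,\ell_n\le\|\nabla\hat\varphi_n-\nabla\varphi\|_\infty\le C\ell_n\quad(d\ge3),\qquad c\,\ell_n^2\le\|\hat\varphi_n-\varphi\|_\infty\le C\ell_n^2\log n\quad(d\ge4).$$

In particular, the $L^1$ rates of [GMS] hold in probability in the supremum norm. We do not close the factor $\log n$ in the last estimate, and we do not prove a limit theorem at a fixed point when $d=4$.

Testing against the Neumann problem comes from [GMS], and the linearization of matching problems from [AST]. The main new step is Lemma 7, a blow-up argument that lets us absorb the quadratic linearization error. It is in the spirit of the compactness method of [AL], and we use it on level sets of maximal functions as in [CP].

## 2. Standard tools

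Let $M$ be the Hardy–Littlewood maximal operator, applied to measures or to absolute values of functions extended by zero. For $x\in\overline\Omega$ put
$$\operatorname{osc}(v;x,\rho)=\inf_{a\in\mathbb R}\rho^{-d}\int_{\Omega\cap B_\rho(x)}|v-a|.$$
This is at most $CMv(x)$. Poincaré's inequality gives
$$\operatorname{osc}(v;x,\rho)\le C\rho^{1-d}\int_{\Omega\cap B_{C\rho}(x)}|\nabla v|.\tag{2}$$

**Elliptic estimates** ([GT], [Mi], [AQ]; see also [GMS, Appendices B, C]). Let $1<p<\infty$.

**(E1)** $\|\mathcal Gh\|_{W^{2,p}}\le C\|h\|_p$.

**(E2)** For each vector field $b\in L^p$ there is a mean-zero $w$ with $\|\nabla w\|_p\le C\|b\|_p$ and $\int\langle A\nabla w,\nabla g\rangle=\int\langle Ab,\nabla g\rangle$ for all $g\in W^{1,p'}(\Omega)$.

**(E3)** $G$ is symmetric, $|\nabla_xG(x,z)|\le C|x-z|^{1-d}$, and $|G(x,z)|\le C|x-z|^{2-d}$. For $d=2$ the last bound is logarithmic, hence at most $C|x-z|^{-1/2}$. For $d=4$ and $x\in\Omega$,
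$$G(x,z)\sim\Big(4\pi^2\sqrt{\det A(x)}\,\langle A(x)^{-1}(z-x),z-x\rangle\Big)^{-1}\quad\text{as }z\to x.$$

**Pointwise Sobolev inequalities.** Put $R_f(y,y')=f(y')-f(y)-\langle\nabla f(y),y'-y\rangle$. If $f\in W^{2,p}(\mathbb R^d)$ and $y,y'$ lie outside a null set, then [BH]
$$\frac{|R_f(y,y')|}{|y-y'|^2}+\frac{|\nabla f(y)-\nabla f(y')|}{|y-y'|}\le C\big(M(D^2f)(y)+M(D^2f)(y')\big).\tag{3}$$
If $d/2<t\le p$, then for a.e. $y$ and all $y'$,
$$|R_f(y,y')|\le C|y-y'|^2\,\big(M(|D^2f|^t)(y)\big)^{1/t}.\tag{4}$$
Inequality (4) follows from the embedding $W^{2,t}\subset C^0$ on the balls $B(y,2^{-j}|y-y'|)$, by summing the differences of successive affine approximations.

**Test functions.** Let $\mathcal Eg$ be the extension of $g\circ S$ to $\mathbb R^d$ by higher-order reflection in boundary charts. It is bounded from $W^{k,p}(\Omega)$ to $W^{k,p}(\mathbb R^d)$ for $k=0,1,2$ and $1\le p\le\infty$. If $g$ vanishes near $\partial\Omega$, then $\mathcal Eg$ vanishes near $\partial\Omega'$.

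For $h\in L^{q'}$, $1<q<\infty$, set $f=\mathcal E\mathcal Gh$. Then $\|f\|_{W^{2,q'}}\le C\|h\|_{q'}$ and $m\,\nabla f(T)=A\nabla\mathcal Gh$. Hence every mean-zero $v\in W^{1,q}(\Omega)$ satisfies
$$\int_\Omega hv\,dx=\int\langle\nabla f(T),\nabla v\rangle\,d\mu.\tag{5}$$

## 3. The blow-up lemma

Given $p\ge2$, the gluing lemma provides $X,X'\sim\mu$ such that, with
$$Y=T(X),\qquad Y'=T(X'),\qquad \tilde Y=\nabla\tilde\varphi(X),\qquad V=\tilde Y-Y',$$
we have $\mathbb E|V|^p=W_p^p$. Note that $Y'-Y=\nabla u(X)-V$. We first recall the estimate of [MBNW1], with a proof that covers nonconvex $\Omega$.

**Lemma 5.** $\|u\|_1\le C\|\nabla u\|_2\le CW_2$.

*Proof.* Take $p=2$. Add the inequalities
$$\tilde\varphi(X')-\tilde\varphi(X)\ge\langle\tilde Y,X'-X\rangle,\qquad \varphi(X)-\varphi(X')\ge\langle Y',X-X'\rangle+\tfrac\kappa2|X-X'|^2$$
and take expectations. This gives $\frac\kappa2\mathbb E|X-X'|^2\le\mathbb E\langle V,X-X'\rangle$, so $\mathbb E|X-X'|^2\le CW_2^2$. Since $T$ is Lipschitz on $\overline\Omega$, the gradient bound follows. The other bound is Poincaré's inequality. ∎

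**Lemma 6.** Let $\tilde\varphi$ be differentiable at $x\in\Omega$, let $z\in\overline\Omega$, and let $R=|x-z|>0$. If $|\nabla\tilde\varphi(x)-T(z)|\le\kappa R/8$, then
$$R^2\le C\min\{\operatorname{osc}(u;x,2R),\ \operatorname{osc}(u;z,2R)\}.$$

*Proof.* The function $D(x,z)=\varphi(x)-\varphi(z)-\langle T(z),x-z\rangle$ satisfies $\frac\kappa2|x-z|^2\le D\le C|x-z|^2$ on $\overline\Omega^2$. Let $\varepsilon>0$ be small. For $x'\in\Omega\cap B_{\varepsilon R}(z)$, convexity of $\tilde\varphi$ gives
$$u(x')-u(x)\ge D(x,z)-D(x',z)+\langle\nabla\tilde\varphi(x)-T(z),x'-x\rangle\ge\tfrac\kappa4R^2-C\varepsilon^2R^2.$$
By the uniform cone condition, the set of $\zeta\in B_{\varepsilon R}$ with $x+\zeta,\,x+2\zeta\in\Omega$ has measure at least $c(\varepsilon R)^d$. For these $\zeta$, convexity gives
$$u(x)-2u(x+\zeta)+u(x+2\zeta)\ge-C\varepsilon^2R^2.$$
Adding, and fixing $\varepsilon$ small, we get $u(x')-2u(x+\zeta)+u(x+2\zeta)\ge\kappa R^2/8$. The left side is unchanged when a constant is subtracted from $u$. Average over $x'$ and $\zeta$. ∎

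Take $T(z)$ to be a point of $\overline{\Omega'}$ nearest to $\nabla\tilde\varphi(x)$. Since $T$ is bi-Lipschitz, Lemmas 5 and 6 give $c_1>0$ such that
$$\operatorname{dist}(\nabla\tilde\varphi(x),\Omega')\le c_1|\nabla u(x)|\ \Longrightarrow\ |\nabla u(x)|^2\le CMu(x)\ \text{ and }\ |\nabla u(x)|^{d+2}\le CW_2.\tag{6}$$

**Lemma 7.** For every $K\ge1$ there is $\delta\in(0,\min(c_1,1))$ such that the following situation cannot occur. The function $\tilde\varphi$ is differentiable at $x_0\in\Omega$, the number $r=|\nabla u(x_0)|$ lies in $(0,\delta]$, conditions (A) and (B) hold, and at least one of (C1), (C2) holds.

- **(A)** $\operatorname{osc}(u;x_0,\rho)\le Kr^2+\delta r\rho$ for all $\rho\ge r$.
- **(B)** $\operatorname{dist}(\nabla\tilde\varphi(x_0),\Omega')\le\delta r$.
- **(C1)** $\big|\int\chi\big(\frac{y-T(x_0)}r\big)\,d(\tilde\nu-\nu)(y)\big|\le\delta r^d$ for every 1-Lipschitz $\chi$ supported in $B_{1/\delta}$ with $|\chi|\le1$.
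- **(C2)** $\tilde\nu$ is carried by $\overline{\Omega'}$, and $MU(x_0)\le\delta r^2$.

*Proof.* Suppose the situation occurs for $\delta_k\to0$, with potentials $\tilde\varphi_k$, points $x_k$ and radii $r_k$. We pass to subsequences freely.

*Step 1: rescaling.* Let $Q_k=D^2\varphi(x_k)^{1/2}$ and use the coordinates
$$x=x_k+r_kQ_k^{-1}\xi,\qquad y=T(x_k)+r_kQ_k\eta.$$
The domain becomes $\Omega_k$. These domains converge locally to a set $\mathbb H$, which is $\mathbb R^d$ or an open half-space, with $0\in\overline{\mathbb H}$. In the second case the boundaries converge locally in $C^2$. The map $T$ becomes a uniformly bi-Lipschitz map $T_k$, which tends to the identity locally uniformly.

Express the source, target and perturbed target in these coordinates and multiply them by $\det Q_k/(m(x_k)r_k^d)$. Call the results $\mu_k,\nu_k,\tilde\nu_k$. The densities of $\mu_k$ are uniformly bounded and converge a.e. to $1_{\mathbb H}$. So $\mu_k$ and $\nu_k$ converge vaguely to Lebesgue measure $\mathcal L_{\mathbb H}$ on $\mathbb H$.

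The convex functions $\phi_k(\xi)=r_k^{-2}(\tilde\varphi_k(x)-\langle T(x_k),x\rangle)+a_k$ satisfy $(\nabla\phi_k)_\#\mu_k=\tilde\nu_k$. By (A), the constants $a_k$ can be chosen so that $\phi_k$ is bounded in $L^1(\Omega_k\cap B_R)$ for every $R$. Hence $\phi_k$ converges locally uniformly in $\mathbb H$ to a convex function $\phi$, and $\nabla\phi_k\to\nabla\phi$ a.e. Moreover (A) gives
$$\inf_aR^{-d}\int_{\mathbb H\cap B_R}\big|\phi-\tfrac12|\xi|^2-a\big|\le CK\qquad(R\ge1).\tag{7}$$

*Step 2: no mass arrives from infinity.* Suppose $\xi\in\Omega_k$ and $|\nabla\phi_k(\xi)|\le L$, where $L\geq1$. Let $x$ be the corresponding point and $R=|x-x_k|$. Either $R\le CLr_k$, or Lemma 6 applies with $z=x_k$ and gives $R^2\le C(Kr_k^2+r_kR)$. In both cases $|\xi|\le C(L+\sqrt K)$.

Thus the $\tilde\nu_k$ have locally bounded mass. By dominated convergence they converge vaguely to $(\nabla\phi)_\#\mathcal L_{\mathbb H}$.

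*Step 3: this limit equals $\mathcal L_{\mathbb H}$.* Under (C1) this is immediate. Under (C2) the limit is carried by $\overline{\mathbb H}$. By density it suffices to test it against $\chi\in C_c^\infty(\mathbb R^d)$ with zero normal derivative on $\partial\mathbb H$.

The rescaled coefficients $A_k=m(x_k)^{-1}Q_kA(x)Q_k$ tend to the identity locally in $C^1$. Therefore
$$\beta_k=\langle A_k\nabla\chi,\mathbf n\rangle/\langle A_k\mathbf n,\mathbf n\rangle\to0\quad\text{in }C^1(\partial\Omega_k).$$
There are functions $\psi_k\to0$ in $C^2(\overline{\Omega_k})$, supported in a fixed ball, that vanish on $\partial\Omega_k$ and have normal derivative $\beta_k$. Indeed, in a flattening chart a $C^1$ datum $\beta$ is lifted by cutting off $\xi_d\int\beta(\xi'+\xi_d\zeta)\,\omega(\zeta)\,d\zeta$, where $\omega$ is a mollifier. So $\chi_k=\chi-\psi_k$ has zero conormal derivative.

Any $g\in C^2(\overline\Omega)$ with zero conormal derivative satisfies $\int g\circ S\,d(\tilde\nu-\nu)=-\int U\operatorname{div}(A\nabla g)$. Applied to $\chi_k$, this identity and (C2) give
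$$\Big|\int\chi_k\circ T_k^{-1}\,d(\tilde\nu_k-\nu_k)\Big|\le C_\chi\,\delta_k .$$
Since $\chi_k\circ T_k^{-1}-\chi\to0$ uniformly and the masses are locally bounded, $\int\chi\,d\tilde\nu_k\to\int_{\mathbb H}\chi$.

*Step 4: rigidity.* If $\mathbb H$ is a half-space, apply the same rigid motion to $\xi$ and $\eta$ so that it becomes $\{\xi_d>0\}$. By Step 3, $\partial_d\phi\ge0$. So $\phi(\xi',|\xi_d|)$, extended to $\xi_d=0$ by monotone limits, is a finite convex function on $\mathbb R^d$. In either case we obtain an entire convex function whose gradient preserves Lebesgue measure.

For a Borel set $E$, we then have $|\partial\phi(E)|=|(\nabla\phi)^{-1}(\partial\phi(E))|=|E|$. The last equality holds because the slopes that are subgradients at two distinct points form a null set. Thus $\det D^2\phi=1$ on $\mathbb R^d$ in the Alexandrov sense.

The Jörgens–Calabi–Pogorelov theorem states that every entire convex Alexandrov solution of this equation is a quadratic polynomial [F, §4.3]. By (7), the polynomial $\phi-\frac12|\xi|^2$ is constant. Hence $\nabla\phi(\xi)=\xi$ on $\mathbb H$, also in the coordinates of Step 1.

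*Step 5: contradiction.* The vectors $\nabla\phi_k(0)$ have length comparable to $1$. So they converge to some $\eta\neq0$, and $\eta\in\overline{\mathbb H}$ by (B). Monotonicity gives $\langle\nabla\phi_k(\xi)-\nabla\phi_k(0),\xi\rangle\ge0$. In the limit, $\langle\xi-\eta,\xi\rangle\ge0$ for a.e. $\xi\in\mathbb H$, and therefore on $\overline{\mathbb H}$. This fails at $\xi=\eta/2$. ∎

By (6), there is $\varepsilon_K>0$ such that, when $W_2\le\varepsilon_K$, the condition $r\le\delta$ follows from (B).

## 4. Proof of Theorem 1

### Part (a)

The lower bound holds because $(Y,\tilde Y)$ is a coupling. By Lemma 5 we may assume $p=2q>2$. Note that $\|\nabla u\|_p<\infty$.

Let $w$ be given by (E2) for $b(x)=\mathbb E[V\mid X'=x]$, and put $e=u-w$. Then $\|\nabla w\|_p\le CW_p$. For $h\in L^{q'}$ and $f=\mathcal E\mathcal Gh$, identity (5) gives
$$\int he=\mathbb E\langle\nabla f(Y),\nabla u(X)\rangle-\mathbb E\langle\nabla f(Y'),V\rangle=\mathbb E\langle\nabla f(Y)-\nabla f(Y'),V\rangle-\mathbb E R_f(Y,Y').$$
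The second equality uses $\mathbb Ef(Y)=\mathbb Ef(Y')$. Both $Y$ and $Y'$ have bounded densities. So (3), Hölder's inequality and the maximal inequality bound the right side by $C\|h\|_{q'}(\|\nabla u\|_p+W_p)^2$. Hence
$$\|e\|_q\le C\|\nabla u\|_p^2.\tag{8}$$

Fix $K$, to be chosen below, and take $\delta$ from Lemma 7. If $W_2>\varepsilon_K$, then $\|\nabla u\|_{L^p(\mu)}\le W_p+\operatorname{diam}\Omega'\le C_KW_p$. So assume $W_2\le\varepsilon_K$.

Let $\theta=c\,\delta^{d+1}$ with $c$ small. For $t>0$ define the measure
$$\lambda_t(E)=\mathbb P(|V|>\theta t,\ Y'\in E)+\mathbb P(|V|>\theta t,\ \tilde Y\in E).$$
Suppose $r=|\nabla u(x_0)|>t$, and put $y_0=T(x_0)$. Splitting according to whether $|V|\le\theta t$, the left side of (C1) is at most
$$\theta\,\nu(B_{2r/\delta}(y_0))+\lambda_t(B_{r/\delta}(y_0))\le C(r/\delta)^d\big(\theta+M\lambda_t(y_0)\big).$$
So (C1) holds if $M\lambda_t(y_0)\le\theta$. Also, by (2),
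$$\operatorname{osc}(u;x_0,\rho)\le CMe(x_0)+C\rho\,M(\nabla w)(x_0).$$
By Lemma 7, the set $\{|\nabla u|>t\}$ is therefore covered, up to a null set, by
$$\{Me>cKt^2\},\quad\{M(\nabla w)>c\delta t\},\quad\{(M\lambda_t)\circ T>\theta\},\quad\{\operatorname{dist}(\nabla\tilde\varphi,\Omega')>\delta t\}.$$
The last two sets have measure at most $C_K\mathbb P(|V|>\theta t)$. This follows from the weak $(1,1)$ inequality and from $\operatorname{dist}(\tilde Y,\Omega')\le|V|$.

Integrate against $pt^{p-1}dt$, and use the maximal inequality and (8):
$$\|\nabla u\|_p^p\le CK^{-q}\|e\|_q^q+C_KW_p^p\le CK^{-q}\|\nabla u\|_p^p+C_KW_p^p.$$
Here $C$ does not depend on $K$. Choosing $K$ large proves (a).

### Part (b)

Now $q'>d/2$. For $h\in L^{q'}$ and $f=\mathcal E\mathcal Gh$ we have $\int hU=(\tilde\nu-\nu)(f)$. By (5),
$$\int h(U-u)=\int R_f(T,T+\nabla u)\,d\mu.$$
Apply (4) with $d/2<t<q'$, and then part (a):
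$$\|u-U\|_q\le C\|\nabla u\|_{2q}^2\le CW_{2q}^2.\tag{9}$$
By (6), $\|\nabla u\|_{2q}^2\le C\|u\|_q$. Hence $\|U\|_q\le C\|u\|_q$.

For the converse, first suppose $W_2\le\varepsilon_K$. Lemma 7 with (C2) gives
$$|\nabla u|^2\le CK^{-1}Mu+\delta^{-1}MU\quad\text{a.e.}$$
With (9) this yields $\|u\|_q\le CK^{-1}\|u\|_q+C_K\|U\|_q$. Fix $K$ large and absorb the first term.

The probability measures on $\overline{\Omega'}$ with $W_2\ge\varepsilon_K$ form a weakly compact set, on which $\|u\|_q\le C$. The functional $\|U\|_q$ is weakly lower semicontinuous. It vanishes only at $\nu$: if $U=0$, then $\tilde\nu=\nu$ on $\Omega'$, and $\nu(\Omega')=1$. So it is bounded away from zero on that set, which finishes the proof. ∎

**Remark.** The proof of (9) needs no support condition if $U$ is defined by $\int hU=(\tilde\nu-\nu)(\mathcal E\mathcal Gh)$. In that form it implies (1). Indeed $W^{2,q'}\subset C^{1,\gamma}$, and $W_{2q}^2\lesssim W_2^{2/q}\lesssim W_2^{1+\gamma}$ for targets in a fixed ball.

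## 5. Empirical targets

### Smoothing the linear term

Let $0<r\le1$. A *smoother at scale $r$* is a linear map $J$ from $L^1(\Omega)$ to bounded Borel functions on $\Omega'$ such that
$$\|Jg\|_{L^j(\nu)}\le C\|g\|_j\quad(j=1,2),\qquad\sup|Jg|\le C\min\{\|g\|_\infty,\ r^{-d}\|g\|_1\}.$$
Let $\tilde\nu$ be carried by $\Omega'$. The functional $g\mapsto(\tilde\nu-\nu)(Jg)$ is represented by some $k\in L^\infty(\Omega)$. Put $U^J=\mathcal Gk\in C^1(\overline\Omega)$. Then
$$U^J(x)=(\tilde\nu-\nu)\big(JG(x,\cdot)\big),\qquad\nabla U^J(x)=(\tilde\nu-\nu)\big(J\nabla_xG(x,\cdot)\big).$$

Our main smoother is $J_rg=(\mathcal Eg)*\omega_r$, where $\omega_r$ is a standard mollifier supported in $B_r$. Write $U_r=U^{J_r}$. With $f=\mathcal E\mathcal Gh$ and $f_r=f*\omega_r$, identity (5) gives
$$\int h(u-U_r)=\int\Big[\langle(\nabla f-\nabla f_r)(T),\nabla u\rangle-R_{f_r}(T,T+\nabla u)\Big]d\mu.\tag{10}$$
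For $1\le t<\infty$ and all $y,\zeta$,
$$\|\nabla f-\nabla f_r\|_{L^t}\le r\|D^2f\|_{L^t},\qquad|R_{f_r}(y,y+\zeta)|\le C|\zeta|^2r^{-d}\int_{B_{r+|\zeta|}(y)}|D^2f|.\tag{11}$$
The last expression is at most $Cr^2(1+|\zeta|/r)^{d+2}M(D^2f)(y)$. By duality and Theorem 1(a), for every $1<q<\infty$,
$$\|u-U_r\|_q\le Cr^2\big(1+W_{(d+2)q}/r\big)^{d+2}.\tag{12}$$

### Moment bounds

Let $\Gamma_a(r)$ equal $1$, $\sqrt{\log(2/r)}$ or $r^{d/2-a}$ according as $a<d/2$, $a=d/2$ or $a>d/2$.

**Lemma 8.** Let $J$ be a smoother at scale $r$. Suppose $|F(z)|\le|z-x|^{-a}$ on $\Omega$, where $x\in\overline\Omega$ and $0<a<d$. Then for $p\ge2$,
$$\|(\hat\nu_n-\nu)(JF)\|_{L^p(\mathbb P)}\le C\sqrt{\frac pn}\;\Gamma_a(r)\Big(1+\sqrt{\frac p{nr^d}}\Big),$$
with $C$ independent of $p$. The same holds for $\hat\nu_n^*-\nu$, with $C$ depending on $p$.

*Proof.* The part of $F$ in $B_r(x)$ has $L^1$ norm at most $Cr^{d-a}$. The rest is bounded by $r^{-a}$ and has $L^2$ norm at most $C\Gamma_a(r)$. Since $r^{d/2-a}\le C\Gamma_a(r)$, the function $\psi=JF$ satisfies $\sup|\psi|\le Cr^{-a}$ and $\|\psi\|_{L^2(\nu)}\le C\Gamma_a(r)$. Now use Bernstein's inequality in the form
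$$\|(\hat\nu_n-\nu)\psi\|_{L^p(\mathbb P)}\le C\sqrt{p/n}\,\|\psi\|_{L^2(\nu)}+C(p/n)\sup|\psi|.$$
For the bootstrap, apply this conditionally to $\hat\nu_n^*-\hat\nu_n$. Applied to $\psi^2$, it also gives $\|\hat\nu_n(\psi^2)\|_{L^p(\mathbb P)}\le C_p(\nu(\psi^2)+n^{-1}\sup\psi^2)$, which controls the conditional variance. ∎

Set $r_n=n^{-1/d}$ for $d\ge3$, and $r_n=\sqrt{\log n/n}$ for $d=2$. By Lemma 8 with $a=d-1$, every smoother at scale $r_n$ satisfies
$$\mathbb E\|\nabla U^J\|_p^p\le C_p\,r_n^p.\tag{13}$$

This gives the familiar bound $\mathbb E\,W_p^p(\hat\nu_n,\nu)\le C_pr_n^p$, by the argument of [P], which we recall. Partition $\Omega$ into the Voronoi cells of a maximal $r_n$-separated subset. Each cell has diameter at most $2r_n$ and measure at least $cr_n^d$. Let $Jg(T(x))$ be the $\mu$-average of $g$ over the cell of $x$; this is a smoother. Let $\mu'$ be proportional to $\mu$ on each cell, with the same cell masses as $S_\#\hat\nu_n$.

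The curve $(1-t)\mu+t\mu'\ge(1-t)\mu$ solves the continuity equation with flux $1_\Omega A\nabla U^J$. The Benamou–Brenier inequality [AGS, Theorem 8.3.1] gives
$$W_p(\mu,\mu')\le C\|\nabla U^J\|_p\int_0^1(1-t)^{-1/p'}dt.$$
Since $W_p(\mu',S_\#\hat\nu_n)\le2r_n$ and $T$ is Lipschitz, the bound follows from (13).

Now put $e_n=u_n-U_{r_n}$. Theorem 1(a), (12), (13) and the Wasserstein bound show that, for all finite $p,q$,
$$\big(\mathbb E\|e_n\|_q^p\big)^{1/p}\le Cr_n^2,\qquad\big(\mathbb E\|\nabla e_n\|_q^p\big)^{1/p}\le Cr_n.\tag{14}$$
The same proof gives (14) for the bootstrap.

### Proof of Theorem 2

Apply Lemma 8 with $a=d-2$, or with $a=1/2$ if $d=2$. For all finite $p$,
$$\sup_x\|U_{r_n}(x)\|_{L^p(\mathbb P)}\le C_pb_n.\tag{15}$$
Since $r_n^2\le Cb_n$, (14) and (15) give the upper bounds, for all moments.

For $d\le3$ the lower bound follows from Theorem 3, since $Z\ne0$.

For $d\ge5$, note that $\nabla\hat\varphi_n$ takes at most $n$ values a.e. So $|\nabla u_n|\ge cn^{-1/d}$ on at least half of $\Omega$. By (6) and the weak $(1,1)$ inequality, $\|u_n\|_1\ge cn^{-2/d}$. This recovers the lower bound of [GMS].

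Let $d=4$ and $r=n^{-1/4}$. Fix $x\in\Omega$ and put $K_x(z)=(J_rG(x,\cdot))(T(z))$. We have $|K_x|\le Cr^{-2}$ and $\int|K_x|\,d\mu\le C$. By the locality of $\mathcal E$, the function $K_x$ stays bounded outside any fixed neighborhood of $x$ as $r\to0$.

For large $L$, the regions $|z-x|\le Lr$ and $|z-x|\ge1/L$ therefore contribute $O_L(1)$ to $\int K_x^2\,d\mu$. Between them, $K_x$ equals the kernel in (E3) up to a relative error that tends to zero as $L\to\infty$, uniformly in $r$. Polar coordinates give
$$\int_{a<|\zeta|<b}\langle A(x)^{-1}\zeta,\zeta\rangle^{-2}\,d\zeta=2\pi^2\sqrt{\det A(x)}\,\log(b/a).$$
Since $\det A=m^4/\det D^2\varphi$, we obtain
$$\operatorname{Var}_\mu K_x\sim\frac{m(x)}{8\pi^2\sqrt{\det A(x)}}\log\frac1r=\sigma^2(x)\log n.$$
The same bounds give $\operatorname{Cov}_\mu(K_x,K_{x'})=O(1)$ for $x\ne x'$.

The variable $\zeta_n(x)=\sqrt{n/\log n}\;U_r(x)$ is a sum of independent centered terms of size $O((\log n)^{-1/2})$. By Lindeberg's theorem, for $x\neq x'$ the pair $(\zeta_n(x),\zeta_n(x'))$ converges to independent centered normal variables with variances $\sigma^2(x)$ and $\sigma^2(x')$.

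Let $\Psi(x,t)$ be continuous with $|\Psi|\le C(1+|t|)^C$. Compute the first two moments using Fubini's theorem, (15) and dominated convergence. This gives
$$\int\Psi(x,\zeta_n(x))\,d\mu\to\int\mathbb E\,\Psi(x,\sigma(x)N)\,d\mu\quad\text{in }L^2(\mathbb P).$$

In particular $F_n(a)=\|\zeta_n-a\|_{L^q(\mu)}$ converges in probability to $F(a)=(\int\mathbb E|\sigma N-a|^q\,d\mu)^{1/q}$. Each $F_n$ is 1-Lipschitz and satisfies $F_n(a)\ge|a|-F_n(0)$. The function $F$ is even and convex. Hence $\inf F_n\to F(0)$ in probability, and in $L^1(\mathbb P)$ by (15).

Taking $\Psi$ to be a bounded Lipschitz function of $t/\sigma(x)$ gives the convergence of the image measures. By (14), $\sqrt{n/\log n}\,\mathbb E\|e_n\|_q\to0$, so both conclusions pass from $U_r$ to $u_n$. ∎

## 6. Proof of Theorem 3

Write $r=r_n$. All the random functions below are Lipschitz. We work in the closure of the Lipschitz functions in $C^{0,s}(\overline\Omega)$, which is separable.

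*Remainder.* If $s+d/q<1$, Morrey's inequality on balls of radius $r$ gives
$$\|v\|_{C^{0,s}}\le Cr^{-s-d/q}\big(\|v\|_q+r\|\nabla v\|_q\big).$$
By (14), $\mathbb E\|e_n\|_{C^{0,s}}\le Cr_n^{2-s-d/q}$. Since $2-s>d/2$, this is $o(n^{-1/2})$ for large $q$.

*Tightness.* Choose $s<s'<2-d/2$. On a Lipschitz domain,
$$|v(x)-v(x')|\le C\int_{\Omega\cap B_{C|x-x'|}(x)}|\nabla v(y)|\,\big(|y-x|^{1-d}+|y-x'|^{1-d}\big)\,dy.$$
Apply this to $G(\cdot,z)$. Use (E3) and $\int_{\mathbb R^d}|y-z|^{1-d}|y-x|^{1-d-s'}dy=C|x-z|^{2-d-s'}$. We get
$$|G(x,z)-G(x',z)|\le C|x-x'|^{s'}\big(|x-z|^{-a}+|x'-z|^{-a}\big),\qquad a=d-2+s'<d/2.$$
Lemma 8 now gives, for every finite $p$,
$$\big\|\sqrt n\,(U_r(x)-U_r(x'))\big\|_{L^p(\mathbb P)}\le C_p|x-x'|^{s'}.$$
Together with (15), Kolmogorov's criterion gives tightness of $\sqrt n\,U_r$ in $C^{0,s}$.

*Identification.* Since $G(x,\cdot)\in L^2$, we have $J_rG(x,\cdot)\to G(x,S(\cdot))$ in $L^2(\nu)$. Hence
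$$\sqrt n\,U_r(x)=\sqrt n\,(\hat\nu_n-\nu)\big(G(x,S(\cdot))\big)+o_{\mathbb P}(1).$$
The multivariate central limit theorem identifies the limit as $Z$.

*Bootstrap.* The remainder and tightness bounds also hold for $\hat\nu_n^*$. So $\sqrt n(\hat\varphi_n^*-\hat\varphi_n)$ is unconditionally tight, and its conditional laws form a tight sequence of random probability measures. Since $n\,\mathbb E|(\hat\nu_n^*-\hat\nu_n)\psi|^2\le\nu(\psi^2)$, its value at $x$ is
$$\sqrt n\,(\hat\nu_n^*-\hat\nu_n)\big(G(x,S(\cdot))\big)+o_{\mathbb P}(1).$$
The bootstrap is consistent for means of square-integrable random vectors. So every limit point of the conditional laws has, almost surely, the marginals of $Z$ on a countable dense set. It therefore equals the law of $Z$.

The norm of a nonzero centered Gaussian vector in a separable Banach space has a continuous distribution function, strictly increasing on $[0,\infty)$. This gives the confidence band.

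*Optimality.* Suppose $Z\in C^{0,t}(\overline\Omega)$ almost surely, where $t\le1$. Fernique's theorem gives $\|G(x,\cdot)-G(x',\cdot)\|_2\le C|x-x'|^t$. Hence $|g(x)-g(x')|\le C|x-x'|^t\|g\|_{H^2}$ for all $g\in C_c^\infty(\Omega)$. This embedding is false for $d=2$, $t=1$, and for $d=3$, $t>1/2$. ∎

## 7. Proof of Theorem 4

### A deterministic estimate

We claim that, for $0<r\le1$,
$$\|\nabla u\|_\infty\le r\ \Longrightarrow\ \operatorname{osc}(u-U_r;x,\rho)\le Cr^2\quad\text{for all }x,\rho.\tag{16}$$
The oscillation is the supremum of $\int h(u-U_r)$ over mean-zero $h$ with $|h|\le\rho^{-d}1_{\Omega\cap B_\rho(x)}$. By (10), (11) and Fubini's theorem, this integral is at most $Cr^2\|g\|_{W^{2,1}}$, where $g=\mathcal Gh$.

On $\Omega\cap B_{C\rho}(x)$, the $W^{2,1}$ norm of $g$ is bounded by Cauchy–Schwarz and (E1). At a point $z$ with $R=|z-x|\ge C\rho$, (2) and (E3) give
$$|g(z)|\le\operatorname{osc}(G(\cdot,z);x,\rho)\le C\rho R^{1-d}.$$
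In this region $g$ solves the homogeneous equation with zero conormal derivative. The scaled interior and boundary Schauder estimates [GT, Corollary 6.3 and Lemma 6.29] give $|\nabla g(z)|+|D^2g(z)|\le C\rho R^{-1-d}$. Integrating, $\|g\|_{W^{2,1}}\le C$, which proves (16).

### Upper bounds

Fix a large $L$, and put $p=\log n$ and $\tau=\sqrt L\,\ell_n$. With probability tending to one, the following hold, with constants independent of $L$.

1. $W_2\le r_n^{1/2}$. By (6), this forces $\Lambda:=\|\nabla u_n\|_\infty=o(1)$.
2. For every $r=2^jL\ell_n\le1$ with $j\ge0$, we have $\|\nabla U_r\|_p\le CL^{-d/2}r$ and $\|U_r\|_p\le C\sqrt{\log n/n}\;\Gamma_{d-2}(r)$.
3. Every cube $Q$ of a fixed grid of mesh $\tau$ satisfies $|\hat\nu_n(Q)-\nu(Q)|\le CL^{-d/4}\tau^d$.

Item 1 is Markov's inequality. In item 2, each of the $O(\log n)$ bounds fails with probability at most $e^{-p}=1/n$, by Lemma 8 and Markov's inequality. Item 3 follows from Bernstein's inequality and a union bound.

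Suppose $\Lambda>L\ell_n$. Choose $r\in[\Lambda,2\Lambda)$ as in item 2, and $x_0$ with $r_0=|\nabla u_n(x_0)|\in[\Lambda/2,\Lambda]$. For $\rho\ge r_0$ we have $\rho^{-d/p}\le C$. So (16), (2) and Hölder's inequality give
$$\operatorname{osc}(u_n;x_0,\rho)\le Kr_0^2+CL^{-d/2}r_0\rho,$$
with $K$ independent of $L$. Take $\delta=\delta(K)$ from Lemma 7. Freezing the test function on each cube and using item 3, the left side of (C1) at scale $r_0$ is at most
$$C(r_0/\delta)^d\big(L^{-1/2}+L^{-d/4}\big).$$
For $L$ large, (A), (B) and (C1) all hold, contradicting Lemma 7. Thus $\Lambda\le L\ell_n$.

Now let $d\ge4$ and $r=L\ell_n$. The function $u_n-U_r$ has mean zero. Summing (16) over $O(\log n)$ dyadic radii shows that its average on $\Omega\cap B_r(x)$ is $O(r^2\log n)$. By item 2 and Hölder's inequality, so is the average of $U_r$. Finally, $u_n(x)$ differs from its own average by at most $Cr\Lambda\le Cr^2$. Hence $\|u_n\|_\infty\le C\ell_n^2\log n$.

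### Lower bounds

For small fixed $\varepsilon$, the set $\Omega'$ contains at least $cn/\log n$ disjoint balls of radius $\varepsilon\ell_n$, each of $\nu$-mass at most $\log n/(2n)$. The expected number of these balls containing no sample point is at least $c\sqrt n/\log n$. The corresponding events are pairwise negatively correlated. By Chebyshev's inequality, some ball is empty with probability tending to one.

On the preimage under $T$ of the concentric ball of half the radius, $|\nabla u_n|\ge\varepsilon\ell_n/2$. So $\Lambda\ge c\ell_n$, and (6) gives $\|u_n\|_\infty\ge c\Lambda^2$. ∎
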